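\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\va}{\mathbf a}
\newcommand{\vb}{\mathbf b}
\newcommand{\vc}{\mathbf c}
\newcommand{\fr}{\mathfrak r}
\newcommand{\hX}{\widehat X}
\newcommand{\hB}{\widehat B}
\newcommand{\hW}{\widehat W}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
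\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Wall crossing over arbitrary bases]{Wall crossing for moduli of stable pairs over arbitrary bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct wall-crossing morphisms for moduli stacks of stable pairs with their full, possibly non-reduced, structure, including the components that contain no normal pair. The earlier constructions of Ascher--Bejleri--Inchiostro--Patakfalvi and Meng--Zhuang require either a reduced closure of a locus of normal pairs or a normalization. The main step is to show that, over any base, the stable models of the fibers of a locally stable family with semiample log canonical divisors form a stable family in Koll\'ar's sense.
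\end{abstract}

\maketitle

\section{Introduction}

Hassett's moduli stacks of weighted pointed curves \cite{Has03} do not change while the weights stay in a chamber, and they are related by morphisms when the weights reach a wall. This applies to every family of curves over every base. In higher dimensions, the corresponding object is Koll\'ar's stack $\cK_\va$ of stable pairs $(X,\sum a_iD_i)$ \cite{Kol23}. It can be non-reduced \cite{Vak06}, and it has components on which every pair is non-normal.

Wall-crossing morphisms have so far been constructed on restricted parts of these stacks; see \cite{DeV26} for a survey. Ascher, Bejleri, Inchiostro and Patakfalvi \cite{ABIP23} work on the seminormalized closure of a locus of klt pairs. Meng and Zhuang \cite[Theorems 1.2, 1.3 and 6.2]{MZ23} work on the reduced closure of a locus of normal pairs, and on the normalized closure when the general pair is not normal. Over a non-reduced base, a stable family has to satisfy two more conditions: its log pluricanonical sheaves must be flat, and its divisors must be K-flat. It is noted at the end of \cite[Section 2]{ABIP23} that it is unclear whether K-flatness survives the passage to a wall.

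We show that both conditions survive, for all semi-log-canonical (slc) pairs. Thus neither reducedness nor normality is needed for wall crossing.

\subsection{Main theorems}

Coefficient vectors are rational. We write $\vb D=\sum b_iD_i$, and a divisor with coefficient $0$ is forgotten. Two adjustments to the picture for curves are necessary.

First, the stacks $\cK_\vb$ need not be constant on any open set of coefficients, even to first order at a klt surface pair (Example \ref{ex:jump}). The stack of a chamber should therefore consist of the families that are stable throughout the chamber. For a rational polytope $\cP\subseteq[0,1]^n$ with relative interior $\cP^\circ$, let $\cK_\cP$ be the stack of marked families $(X;D_1,\dots,D_n)\to S$ such that $(X,\vb D)\to S$ is
\begin{itemize}
\item stable for every $\vb\in\cP^\circ$, and
\item locally stable, with $K_{X_s}+\vb D_s$ semiample for all $s\in S$, for every $\vb\in\cP$.
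\end{itemize}
Here $S$ is arbitrary, and $D_i$ is omitted if $b_i$ vanishes on $\cP$. In particular $\cK_{\{\vb\}}=\cK_\vb$. The semiampleness requirement would follow from abundance, and it is automatic when coefficients are lowered to positive values; see Remark \ref{rem:boundary}.

Second, let $(X,\Delta)$ be a projective slc pair of dimension $d$ with $K_X+\Delta$ semiample. Its ample model $Y$ need not be $S_2$ (Example \ref{ex:planes}). We define the \emph{stable model} $Z$ to be the $S_2$-ification of the union of the $d$-dimensional components of $Y$, with the pushed-forward boundary. It is a stable pair, possibly disconnected or empty. If $X$ is a normal variety and $K_X+\Delta$ is big, then $Z=Y$ is the log canonical model.

\begin{thm}[wall crossing]\label{main:wall}
Let $\cP\subseteq[0,1]^n$ be a rational polytope.
\begin{enumerate}
\item $\cK_\cP$ is a separated Deligne--Mumford stack locally of finite type, and $\cK_\cP\to\cK_\vb$ is a monomorphism for every $\vb\in\cP^\circ$.
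\item For every rational polytope $\cQ\subseteq\cP$, in particular for every face, there is a morphism
\[\alpha_{\cP\cQ}\colon\cK_\cP\to\cK_\cQ\]
that sends $(X,D)$ to the stable model of $(X,\vb D)$, for any $\vb\in\cQ^\circ$. For $\cR\subseteq\cQ\subseteq\cP$ we have $\alpha_{\cQ\cR}\circ\alpha_{\cP\cQ}\cong\alpha_{\cP\cR}$.
\item The locus in $\cK_\cP$ where this stable model equals the ample model is open and closed. Over it, $\alpha_{\cP\cQ}$ lifts to a morphism of the universal families.
\end{enumerate}
\end{thm}

Faces on which some coefficients vanish are allowed, so (2) includes forgetful morphisms. By (3), if a connected component of $\cK_\cP$ contains one normal variety with $K_X+\vb D$ big, then $\alpha_{\cP\cQ}$ is given by ample models on that whole component.

Restricting to the closure of a given family, we obtain the following.

\begin{thm}[chambers]\label{main:chambers}
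Let $\cP\subseteq[0,1]^n$ be a rational polytope, and let $(X,D)\to S$ be a marked family such that $(X,\vb D)\to S$ is locally stable for every $\vb\in\cP$. Assume one of the following.
\begin{enumerate}
\item[(a)] $S$ is any scheme of finite type, and $K_{X_s}+\vb D_s$ is semiample for all $s\in S$ and $\vb\in\cP$.
\item[(b)] $S$ is a normal variety, and the generic fiber has a semi-log-canonical model in the sense of \cite[Definition 4.14]{MZ23} at every point of $\cP$, rational or not.
\end{enumerate}
Let $\cM_\vb\subseteq\cK_\vb$ be the scheme-theoretic image of the morphism $\Phi_\vb\colon S\to\cK_\vb$ given by Theorem \ref{main:wall} in case \textup{(a)} and by \cite[Theorem 4.10]{MZ23} in case \textup{(b)}. Then there are a finite rational polyhedral decomposition $\cP=\bigcup\cP_i$ and closed substacks $\cM_i\subseteq\cK_{\cP_i}$, proper over the ground field, such that:
\begin{enumerate}
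\item $\cM_i$ maps isomorphically onto $\cM_\vb$ for every $\vb\in\cP_i^\circ$.
\item If $\cP_j$ is a face of $\cP_i$, then $\alpha_{\cP_i\cP_j}$ restricts to a surjective morphism $\cM_i\to\cM_j$ compatible with the morphisms from $S$.
\end{enumerate}
\end{thm}

Case (b) is the setting of \cite[Theorem 6.2]{MZ23}, from which Theorems 1.2 and 1.3 of that paper are deduced. There, statement (2) is proved when the generic fiber is normal, and otherwise only for the normalizations of the $\cM_i$. In case (a), the stacks $\cM_i$ may be non-reduced.

Two limitations remain. A reduction morphism across several walls requires inverting wall-crossing morphisms, and this does need a normalization \cite[Section 8.1]{ABIP23}. Also, the finiteness in Theorem \ref{main:chambers} concerns a given family, and it fails for the collection of all pairs of bounded volume \cite[Section 7.3]{MZ23}. We do not know whether it holds for all pairs with a fixed polynomial $\vb\mapsto(K_X+\vb D)^d$.

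\subsection{Other results}

Both theorems rest on the following statement about a single coefficient vector.

\begin{thm}\label{main:model}
Let $(X,\va D)\to S$ be a locally stable family over an arbitrary base, with $K_{X_s}+\va D_s$ semiample for every $s\in S$.
\begin{enumerate}
\item $K_{X/S}+\va D$ is semiample over $S$. Its ample model $Y$ is flat over $S$ and commutes with base change.
\item There is a canonical stable family $(Z,\va D_Z)\to S$, with a finite morphism $\nu\colon Z\to Y$, whose fibers are the stable models of the fibers of $X$. It commutes with base change.
\item The set of $s\in S$ for which $\nu_s$ is an isomorphism is open and closed, and $\nu$ is an isomorphism over it.
\end{enumerate}
\end{thm}

For a reduced base and normal generic fibers, this follows from \cite[Lemmas 4.4 and 4.9]{MZ23}. See \cite[Theorem 5.1]{ABIP23} and \cite[Proposition 8.35]{Kol23} for related earlier results.

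The proof takes place over Artin rings. The first ingredient is an extension theorem for log pluricanonical forms that only requires the deformation to be given outside codimension three (Theorem \ref{thm:extension}). It combines Levine's idea of extracting a root of a general pluricanonical form \cite{Lev83} with the use of topological cohomology classes as in \cite{KK10}. The injectivity statement behind it is a variant of those in \cite{EV92,Amb14}. As a consequence, the flatness conditions on a deformation of a stable pair are automatic in codimension three (Corollary \ref{cor:codim3}). Koll\'ar and Kov\'acs proved a local form of this for standard coefficients, and raised the case of general coefficients \cite[Section 5]{KK23}.

The second ingredient is a direct study of the ample model in codimensions one and two. The third is a description of K-flatness by traces, which makes sense for morphisms that are not finite. The idea of describing families of cycles by traces of differential forms is taken from Ang\'eniol \cite{Ang81}.

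\subsection{Outline}

Section \ref{sec:prelim} fixes the definitions, and Section \ref{sec:extension} proves the extension theorem. Theorem \ref{main:model} is proved in Section \ref{sec:model}, except for K-flatness, which is treated in Section \ref{sec:Kflat}. Theorems \ref{main:wall} and \ref{main:chambers} are deduced in Section \ref{sec:wall}. Section \ref{sec:examples} contains the two examples mentioned above.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}

The ground field $k$ is algebraically closed of characteristic $0$, and base schemes are of finite type over $k$. The dimension of a point is the dimension of its closure. We write $A$ for an Artin local $k$-algebra with residue field $k$. The closed fiber of a scheme $X$ over $A$ is $X_0$, and that of a sheaf $\cF$ is $\cF^0$. In inductions on the length of $A$, we let $\epsilon\neq0$ be an element of the maximal ideal that is annihilated by the maximal ideal, and a prime denotes restriction to $A'=A/(\epsilon)$.

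We use \cite{Kol13} for singularities of pairs. We also use the following result of Fujino and Gongyo \cite[Theorem 1.4]{FG14}: the log canonical divisor of a projective slc pair is semiample if its pullback to the normalization is.

\subsection{Families of stable pairs}

Let $X\to S$ be flat with demi-normal fibers of pure dimension $d\ge1$. A \emph{relative Mumford divisor} $D$ is the closure of an effective relative Cartier divisor on an open subset whose complement has codimension at least $2$ in each fiber, such that each $X_s$ is smooth at the generic points of $D_s$. A \emph{marked family} is a projective $X\to S$ as above with relative Mumford divisors $D_1,\dots,D_n$. The $D_i$ may be zero and may have common components.

Suppose that $S=\Spec A$ and that $\phi\colon X\to\bP^d_A$ is finite. Then $\phi_*D$ is the relative Mumford divisor given at its generic points by the Fitting ideal of $\phi_*\cO_D$. The divisor $D$ is \emph{K-flat} if $\phi_*D$ is a relative Cartier divisor for every such $\phi$. Over a general base, K-flatness can be tested on Artin subschemes. Flat divisors are K-flat. See \cite[\S\S2--6]{Kol19} or \cite[Chapter 7]{Kol23}.

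Let $\Delta=\va D$ with $0<a_i\le1$. For an integer $m$ with $m\va$ integral and a subset $J\subseteq\{i\mid a_i=1\}$, put
\[D_J=\sum_{j\in J}D_j,\qquad \cF_{m,J}=\omega_{X/S}^{[m]}(m\Delta-D_J),\qquad\cF_m=\cF_{m,\emptyset}.\]
These sheaves are pushed forward from the open set where $X\to S$ is Gorenstein and the $D_i$ are Cartier. The letters $m$ and $J$ always denote data of this kind.

\begin{defi}[{\cite[Section 8.2]{Kol23}}]
The family $(X,\Delta)\to S$ is \emph{locally stable} if
\begin{enumerate}
\item[(L1)] its fibers are slc,
\item[(L2)] every $\cF_{m,J}$ is flat over $S$ and commutes with base change, and
\item[(L3)] every $D_i$ is K-flat.
\end{enumerate}
It is \emph{stable} if moreover $K_{X/S}+\Delta$ is ample over $S$.
\end{defi}

One can also impose (L2) only for $J=\emptyset$, and all our proofs apply to that variant. Over a reduced base, local stability just means that (L1) holds and $K_{X/S}+\Delta$ is $\Q$-Cartier, as in \cite{MZ23}. By \cite[Chapter 8]{Kol23}, stable families form a stack $\cK_\va$ that is a disjoint union of proper Deligne--Mumford stacks. We allow disconnected and empty fibers, which only adds the symmetric powers of the stack of connected pairs.

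\subsection{Hulls}

The \emph{hull} of a coherent sheaf $F$ of dimension $d$ on a scheme of finite type over a field is the $S_2$-ification of its largest quotient of pure dimension $d$. A hull of a sheaf $F$ on $Y\to S$ is a map from $F$ to an $S$-flat coherent sheaf, with fibers of constant dimension, that is a hull on every fiber. It is unique if it exists, and it equals the push-forward of its restriction to any open set whose complement has fiberwise codimension at least $2$ in its support \cite[Lemma 18]{Kol08a}.

\begin{thm}[{\cite[Theorem 21]{Kol08a}}]\label{thm:hull}
Let $Y\to S$ be projective and let $F$ be coherent on $Y$. There is a locally closed decomposition $S^H\to S$ such that $F_T$ has a hull if and only if $T\to S$ factors through $S^H$.
\end{thm}

In particular, $F$ has a hull if its restriction to every Artin subscheme of $S$ has one. Over an Artin ring we use the following standard criterion.

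\begin{lemma}\label{lem:flat}
Let $j\colon V\to Y$ be a continuous map and let $\cG$ be a sheaf of flat $A$-modules on $V$. If $j_*\cG\to j_*\cG^0$ is surjective, then $j_*\cG$ is flat over $A$ with closed fiber $j_*\cG^0$.
\end{lemma}

\begin{proof}
The functor $M\mapsto j_*(\cG\otimes M)$ on finite $A$-modules is left exact. By induction on the length of $M$, the map $(j_*\cG)\otimes M\to j_*(\cG\otimes M)$ is surjective. Hence the functor is exact, and so it equals $(j_*\cG)\otimes-$.
\end{proof}

\section{Extension of log pluricanonical forms}\label{sec:extension}

The result of this section will be applied twice: to the given family, and to its stable model, which at first is only known to be flat outside codimension three.

\begin{thm}\label{thm:extension}
Let $(X_0,\Delta_0)$ be a projective marked slc pair of dimension $d$ with $K_{X_0}+\Delta_0$ semiample. Let $W_0\subseteq X_0$ be an open subset whose complement has codimension at least $3$. Let $(W,\Delta)\to\Spec A$ be a flat deformation of $W_0$, with relative Mumford divisors extending the marking, that satisfies \textup{(L2)}. Then
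\[H^0(W,\cF_{m,J})\to H^0(W_0,\cF^0_{m,J})=H^0(X_0,\cF^0_{m,J})\]
is surjective for all $m\ge2$ and all $J$.
\end{thm}

Here $\cF^0_{m,J}$ also denotes the corresponding $S_2$ sheaf on $X_0$. By the Lefschetz principle we may take $k=\C$ in the proof.

Let $T_0$ be a separated Gorenstein scheme of pure dimension $d$ over $\C$. Duality on any compactification gives the trace map $\Tr\colon H^d_c(T_0^\an,\omega_{T_0})\to\C$. We call a class $\zeta\in H^1(T_0,\omega_{T_0})$ \emph{null} if
\[\Tr(\zeta\cup\gamma)=0\quad\text{for all }\gamma\in H_c^{d-1}(T_0^\an,\C).\]
We will show that obstructions to extending forms are null on a suitable cover, and that this forces them to vanish.

\begin{lemma}\label{lem:null}
Let $T$ be a flat deformation of $T_0$ over $A$. Then the image of the connecting map $\delta\colon H^0(T',\omega_{T'/A'})\to H^1(T_0,\omega_{T_0})$ consists of null classes.
\end{lemma}

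\begin{proof}
Choose a compactification $q\colon\overline T\to\Spec A$, not necessarily flat. For a finite $A$-module $M$, the complex $q^!M$ restricts to $\omega_{T/A}\otimes M[d]$ on $T$. Extension by zero, GAGA and duality give a map
\[H^d_c(T^\an,\omega_{T/A}\otimes M)\to\mathbb H^0(\overline T,q^!M)\to M.\]
It is functorial in $M$, and for $M=\C$ it is the trace of $T_0$. A class $\zeta$ in the image of $\delta$ is killed by $\epsilon\colon\omega_{T_0}\to\omega_{T/A}$, and hence so is $\zeta\cup\gamma$. Functoriality for the injection $\epsilon\colon\C\to A$ gives $\Tr(\zeta\cup\gamma)=0$.
\end{proof}

We now construct the cover. Fix $m\ge2$ and $J$, and write $F=\cF^0_{m,J}$ and $B=(D_J)_0$. Choose $N\ge m$ such that $\cF^0_N$ is invertible and globally generated. Let $s_0$ be a general section, with zero divisor $H$, so that $(X_0,\Delta_0+H)$ is slc.

Remove a closed subset of codimension at least $2$ from $W_0\setminus\Supp(\Delta_0-B+H)$ to obtain an open set $U_0$ on which $X_0$ has only double normal crossings, $B$ is smooth and lies in the smooth locus, and $D_J$ is Cartier. On $U_0$ the section $s_0$ trivializes $\omega_{U_0}(B)^{\otimes N}$, so its $N$-th roots form a $\mu_N$-torsor. By \cite[5.23]{Kol13}, $U_0$ also has an \'etale double cover whose irreducible components are smooth. Let $p\colon T_0\to U_0$ be the fiber product of these two covers, and let $\theta$ be the tautological root of $s_0$. It generates $\omega_{T_0}(p^*B)$ and gives an isomorphism
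\[\theta^{1-m}\colon p^*F\xrightarrow{\ \sim\ }\omega_{T_0}.\]

\begin{lemma}\label{lem:injective}
If $\xi\in H^1(W_0,F)$ and $\theta^{1-m}p^*\xi$ is null, then $\xi=0$.
\end{lemma}

\begin{proof}
Extend $p$ to a finite morphism to $X_0$. Blow up outside $T_0$ so that the boundary is the support of a Cartier divisor and the closures of $p^*B$ and $\Sing T_0$ are disjoint. Then take a semi log resolution \cite[Corollary 17]{Kol08b}. We obtain a projective morphism $h\colon\hX\to X_0$ with $h^{-1}(U_0)=T_0$ dense in $\hX$. Let $\Sigma=\hX\setminus T_0$ with its reduced structure, and let $\hB$ be the closure of $p^*B$. Locally, $(\hX,\Sigma+\hB)$ is either log smooth or of the form $\bigl((x_1x_2=0),(x_3\cdots x_r=0)\bigr)$. The double locus $\widehat\Gamma$ is the closure of $\Sing T_0$. The divisor $\hB$ is disjoint from $\widehat\Gamma$, and it is smooth because it is smooth outside $\Sigma$. Put
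\[M=\left\lfloor\tfrac mN h^*H\right\rfloor,\qquad\cN=\cO_{\hX}(M-\hB),\qquad\hW=h^{-1}(W_0).\]
The local description shows that $M$ is Cartier.

\emph{Step 1. The map $\sigma\mapsto\theta^{1-m}\sigma$ extends to a split injection}
\begin{equation}\label{eq:split}
F\xrightarrow{\ \theta^{-m}\ }h_*\cN\xrightarrow{\ \theta\ }h_*\omega_{\hX}(\Sigma).
\end{equation}
Let $E$ be a component of $\Sigma$. For a local section $\sigma$ of $F$ we have $(\sigma/\theta^m)^N=\sigma^N/s_0^m$, so $\ord_E(\sigma/\theta^m)\ge-\frac mN\ord_Eh^*H$. This gives the first map. Write $K_{\hX}+\widehat\Delta=h^*(K_{X_0}+\Delta_0)$. Then $\ord_E\theta=\ord_E(\frac1Nh^*H-\widehat\Delta)$, and $\ord_E(\widehat\Delta+h^*H)\le1$ because $(X_0,\Delta_0+H)$ is slc. For a local section $g$ of $\cN$ we get
\[\ord_E(g\theta)\ge-\ord_E\bigl(\widehat\Delta+\tfrac{m-1}Nh^*H\bigr)\ge-1.\]
This gives the second map.

The splitting is $\eta\mapsto(\deg p)^{-1}\tr_p(\theta^{m-1}\eta)$. Since $F$ is $S_2$, it suffices to check that this lands in $F$ at the generic point of each component $P$ of $\Delta_0-B+H$. Let $c$ and $c'$ be the coefficients of $P$ in $\Delta_0$ and $H$. Let $x$ be an equation of $P$, and let $\tau$ generate $\omega_{X_0}$ there. Normalize the valuations over $P$ so that $x$ has order $1$. Over $P$, the sheaf $\omega_{\hX}(\Sigma)$ is generated by $\tau/x$, and $\theta/\tau$ has order $c'/N-c$. So $\theta^{m-1}\eta/\tau^m$ has order at least
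\[-mc-1+c+\tfrac{m-1}Nc'>-mc-1.\]
Its trace has integral order, hence order at least $-mc$, as required.

\emph{Step 2. The restriction $H^1(\hX,\cN)\to H^1(\hW,\cN)$ is surjective.}
Let $n\colon\hX^\nu\to\hX$ be the normalization. Twist the residue sequence
\[0\to n_*\omega_{\hX^\nu}\to\omega_{\hX}(\hB)\to\omega_{\widehat\Gamma}\oplus\omega_{\hB}\to0\]
by $-M$. Over $X_0$, the divisor $-M$ is $\Q$-linearly equivalent to the fractional part of $\frac mNh^*H$. This fractional part restricts to a simple normal crossing divisor on each of the smooth schemes $\hX^\nu$, $\widehat\Gamma$ and $\hB$. Every component of these schemes meets $T_0$, so it is generically finite over its image in $X_0$. Relative Kawamata--Viehweg vanishing now gives $R^ih_*(\omega_{\hX}\otimes\cN^{-1})=0$ for $i>0$. By duality,
\[Rh_*\cN\cong R\mathcal Hom(\mathcal E[d],\omega^\bullet_{X_0}),\qquad\text{where }\mathcal E=h_*(\omega_{\hX}\otimes\cN^{-1}).\]
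Let $\Lambda=X_0\setminus W_0$. The sections of the residual complex of $X_0$ with support in $\Lambda$ lie in degrees at least $-\dim\Lambda$. Hence $\mathbb H^i_\Lambda(X_0,Rh_*\cN)=0$ for $i<d-\dim\Lambda$. In particular this holds for $i=2$, which proves the claim.

\emph{Step 3.} By Step 1 and the Leray spectral sequence, \eqref{eq:split} induces an injection
\[H^1(W_0,F)\to H^1(\hW,\omega_{\hX}(\Sigma))\]
that factors through $H^1(\hW,\cN)$. By Step 2, the image of $\xi$ is the restriction of a class $\widehat\xi\in H^1(\hX,\omega_{\hX}(\Sigma))$. The restriction of $\widehat\xi$ to $T_0$ is null. So under Serre duality, $\widehat\xi$ is orthogonal to the image of
\[H^{d-1}_c(T_0^\an,\C)\to H^{d-1}(\hX,\cO_{\hX}(-\Sigma)).\]
This map is surjective because $\hX$ and $\Sigma$ are proper and Du Bois \cite[Section 4]{Kov11}. Hence $\widehat\xi=0$, and so $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extension}]
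By induction, we may assume that the theorem holds over $A'$. A section $\sigma'$ of $\cF_{m,J}$ on $W'$ lifts to $W$ if and only if its obstruction $\delta(\sigma')\in H^1(W_0,\cF^0_{m,J})$ vanishes.

First consider $(m,J)=(N,\emptyset)$, where $N\ge2$ and $\cF_N^0$ is invertible and globally generated. Lift a general section $s_0$ to a section $s'$ on $W'$. The cover $T_0\to U_0$ extends uniquely to an \'etale cover $T$ of the corresponding open subset of $W$. The root $\theta$ extends uniquely to a root $\theta'\in H^0(T',\omega_{T'/A'})$ of $s'$. Choose local lifts $\theta_\lambda$ of $\theta'$ to $T$. Then the $\theta_\lambda^N$ are local lifts of $s'$, and
\[\theta_\lambda^N-\theta_\mu^N=N\theta^{N-1}(\theta_\lambda-\theta_\mu).\]
Thus $\theta^{1-N}p^*\delta(s')=N\delta(\theta')$. This class is null by Lemma \ref{lem:null}, so $\delta(s')=0$ by Lemma \ref{lem:injective}. General sections span, so this case is proved.

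Now let $(m,J)$ be arbitrary, and choose $N$ and $s_0$ as before Lemma \ref{lem:injective}. By the first case $s_0$ lifts to $W$, so $\theta$ lifts to a generator of $\omega_{T/A}(p^*D_J)$. The isomorphism $\theta^{1-m}$ is then defined over $A$, and it commutes with $\delta$. The same two lemmas give $\delta(\sigma')=0$ for every $\sigma'$.
\end{proof}

\begin{coro}\label{cor:codim3}
In Theorem \ref{thm:extension}, suppose that $K_{X_0}+\Delta_0$ is ample, and let $\iota\colon W_0\to X_0$ be the inclusion. Then $\iota_*\cF_{m,J}$ is flat over $A$ with closed fiber $\cF^0_{m,J}$, for all $m$ and $J$. In particular, $\iota_*\cO_W$ defines a flat deformation of $X_0$ that satisfies \textup{(L2)}.
\end{coro}

\begin{proof}
Locally on $X_0$, a section of $\cF^0_{m,J}$ has the form $\sigma_0/s_0^l$ with $l\gg0$, where $s_0$ and $\sigma_0$ are global sections of $\cF^0_N$ and $\cF^0_{m+lN,J}$. Both lift by Theorem \ref{thm:extension}. Now apply Lemma \ref{lem:flat}.
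\end{proof}

\section{Stable models of locally stable families}\label{sec:model}

In this section we prove Theorem \ref{main:model}, apart from condition (L3) for $Z$. Throughout, $f\colon(X,\Delta=\va D)\to S$ is locally stable of relative dimension $d$, and all $a_i$ are positive.

\subsection{The ample model}

\begin{prop}\label{prop:ample}
The set of $s\in S$ for which $K_{X_s}+\Delta_s$ is semiample is open. Over this set, Theorem \ref{main:model}\textup{(1)} holds.
\end{prop}

\begin{proof}
Let $s$ be a closed point of this set and let $m\ge2$. Apply Theorem \ref{thm:extension} with $W_0=X_s$ to the infinitesimal neighborhoods of $s$. By the theorem on formal functions, $f_*\cF_m\to H^0(X_s,\cF_m|_{X_s})$ is surjective. By cohomology and base change, $f_*\cF_m$ is locally free near $s$ and commutes with base change. For sufficiently divisible $N$, the sheaf $\cF_N$ is therefore invertible and relatively globally generated near $s$. It follows that $Y=\Proj_S\bigoplus_lf_*\cF_{lN}$ is flat and commutes with base change.
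\end{proof}

From now on, we assume that $K_{X_s}+\Delta_s$ is semiample for all $s$. Let $\pi\colon X\to Y$ be the ample model, and write $\cF_N=\pi^*L$ with $L$ ample over $S$. We have $\pi_*\cO_X=\cO_Y$, and this remains true after any base change. If $S=\Spec A$, then Theorem \ref{thm:extension}, after twisting by a large power of $L$, shows that
\begin{equation}\label{eq:onto}
\pi_*\cF_{m,J}\to\pi_*\cF^0_{m,J}\quad\text{is surjective for all $m$ and $J$.}
\end{equation}

We call a point of a fiber $Y_s$ \emph{essential} if it has dimension at least $d-1$ and lies on a $d$-dimensional component of $Y_s$. An open subset $V\subseteq Y$ is \emph{large} if every $V_s$ has pure dimension $d$ and contains all essential points of $Y_s$.

\subsection{Codimension one}

At essential points, $\pi$ behaves like a contraction of weighted curves in \cite{Has03}.

\begin{lemma}\label{lem:curves}
Let $S=\Spec A$, and let $y$ be an essential point over which $\pi$ is not an isomorphism. Then $C=\pi^{-1}(y)_{\rm red}$ is a nodal curve of arithmetic genus $0$ over $k(y)$, and either
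\begin{enumerate}
\item[(i)] $Y_0$ has a node at $y$ and $C\cap\Supp\Delta=\emptyset$, or
\item[(ii)] $Y_0$ is regular at $y$ and $\deg\Delta|_C=1$.
\end{enumerate}
Over $\Spec\cO_{Y,y}$ we have $R\pi_*\cO_X=\cO_Y$, and every line bundle that has degree $0$ on all components of $C$ is trivial.
\end{lemma}

\begin{proof}
Localize at $y$. Then all points of $X_0$ have codimension at most one, so they are regular points or nodes. Since $\pi_*\cO_X=\cO_Y$, the fiber over $y$ is geometrically connected and not finite. Hence $\dim y=d-1$, and $C$ is a nodal curve that is a union of components of $X_0$.

Let $X_1$ be the union of the other components. It is nonempty and finite over $Y_0$. Its closed points lie on $C$, so they are nodes of $X_0$. Thus $X_1$ is regular and $\Gamma=X_1\cap C$ is reduced. As $K_{X_0}+\Delta_0$ is trivial on $C$, adjunction gives
\[2p_a(C)-2+\deg\Gamma+\deg\Delta|_C=0.\]
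Since $\deg\Gamma\ge1$, we get $p_a(C)=0$ and $\deg\Gamma\in\{1,2\}$. The ring $\cO_{Y_0,y}$ consists of the functions on $X_1$ whose restriction to $\Gamma$ lies in $k(y)$. This gives (i) if $\deg\Gamma=2$, and (ii) if $\deg\Gamma=1$.

The sequence $0\to\cO_{X_1}(-\Gamma)\to\cO_{X_0}\to\cO_C\to0$ shows that $R^1\pi_*\cO_{X_0}=0$, and hence $R^1\pi_*\cO_X=0$. A line bundle of degree $0$ on all components is trivial on $C$. A generator extends over the semilocal scheme $X_1$, and then lifts to $X$ because $R^1\pi_*\cO_{X_0}=0$.
\end{proof}

For general $S$, let $V\subseteq Y$ be the open set of points $y$ such that:
\begin{itemize}
\item $Y\to S$ is Gorenstein of pure relative dimension $d$ at $y$, and is smooth at $y$ if $y\in\pi(\Supp\Delta)$;
\item along $\pi^{-1}(y)$, the morphism $f$ is Gorenstein, and each $D_i$ is a relative Cartier divisor that is quasi-finite over $Y$.
\end{itemize}
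By Lemma \ref{lem:curves}, $V$ is large. On $V$, the sheaf $\pi_*\cO_{D_i}$ is flat over $S$, is supported in the smooth locus, and has Cohen--Macaulay fibers of dimension $d-1$. So it locally has a free resolution of length one. Its Fitting ideal defines a relative Cartier divisor $D_{V,i}=\pi_*D_i$ on $V$, which commutes with base change. Let $j\colon V\to Y$ be the inclusion, and put
\[\cG_{m,J}=\omega_{V/S}^{\otimes m}(m\va D_V-D_{V,J}),\qquad\nu\colon Z=\Spec_Yj_*\cO_V\to Y.\]
Let $D_{Z,i}$ be the closure of $D_{V,i}$ in $Z$. None of $Z$, $D_{Z,i}$ and $j_*\cG_{m,J}$ changes when $V$ is replaced by a smaller large open set.

\begin{lemma}\label{lem:crepant}
Let $S=\Spec A$. After shrinking $V$ to a large open subset, we have $\pi_*\cF_{m,J}|_V=\cG_{m,J}$ for all $m$ and $J$, as sheaves of rational pluricanonical forms.
\end{lemma}

\begin{proof}
Up to twisting by $L$ there are only finitely many sheaves to consider. So it suffices to prove the equality after localizing at a point $y$ as in Lemma \ref{lem:curves}. There, duality gives $R\pi_*\omega_{X/A}=\omega_{Y/A}$. In case (i), $\omega_{X/A}$ has degree $0$ on the components of $C$. Hence $\omega_{X/A}=\pi^*\omega_{Y/A}$, and the claim follows.

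In case (ii), $Y$ is smooth over $A$, so $R\pi_*M$ is perfect for every line bundle $M$ on $X$. Put $\Nm(M)=\det R\pi_*M$, in the sense of \cite{KM76}. We regard it as an invertible submodule of the stalk of $M$ over the generic point of $Y$, where $\pi$ is an isomorphism. Let $E$ be an effective relative Cartier divisor on $X$. Then $E$ is finite over $Y$, and every line bundle on $E$ is trivial. The restriction sequence of $E$ therefore gives
\[\Nm(M(E))=\Nm(M)(\pi_*E).\]
Every line bundle is a difference of two such divisors, and $\Nm(\cO_X)=\cO_Y$. Hence $\Nm$ is multiplicative, and $\Nm(\cF_m)=\cG_m$. By Lemma \ref{lem:curves}, $\cF_m$ is a pullback from $Y$, so $\cF_m=\pi^*\cG_m$.

Finally, $D_J$ is either disjoint from $C$ or has degree one on it. In the second case $D_J\to Y$ is a closed immersion with image $D_{V,J}$. In both cases $\pi_*\cO_X(-D_J)=\cO_Y(-D_{V,J})$.
\end{proof}

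\begin{coro}\label{cor:fiber}
If $S=\Spec k$, then $(Z,\va D_Z)$ is the stable model of $(X,\Delta)$. It is a stable pair, and $\omega_Z^{[N]}(N\va D_Z)=\nu^*L$.
\end{coro}

\begin{proof}
By construction, $Z$ is the $S_2$-ification of the $d$-dimensional part of $Y$. It is demi-normal by Lemma \ref{lem:curves}. The formula holds on $V$ by Lemma \ref{lem:crepant}, hence on $Z$, so $K_Z+\va D_Z$ is ample. Each component of the normalization of $Z$ is the birational image of a component of the normalization of $X$. The formula shows that this morphism is crepant when the conductors are included in the boundaries. Hence $(Z,\va D_Z)$ is slc.
\end{proof}

\subsection{Codimension two}

Let $S=\Spec A$, and let $y$ be a point of dimension $d-2$ on a $d$-dimensional component of $Y_0$. Put
\[R=(j_*\cO_{V_0})_y,\qquad M_{m,J}=(j_*\cG^0_{m,J})_y.\]
Let $\fr$ be the Jacobson radical of the semilocal ring $R$, and let $\ell$ generate $L$ at $y$.

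\begin{lemma}\label{lem:radical}
If $\sigma\in M_{m,J}$ and $\sigma^N/\ell^m\in\fr$, then $\sigma$ lies in the image of $(\pi_*\cF^0_{m,J})_y$. In particular, the image of $\cO_{Y_0,y}\to R$ contains $\fr$, and $R$ is unramified over $\cO_{Y_0,y}$.
\end{lemma}

\begin{proof}
Localize at $y$. We may assume that $y\notin V$. Then $V_0$ is open and closed in the punctured spectrum. View $\sigma$ as a section of $\cF^0_{m,J}$ on $\pi^{-1}(V_0)$, and extend it by zero to $X_0\setminus\pi^{-1}(y)$ and to the generic points of $X_0$ over $y$. Since $\cF^0_{m,J}$ is $S_2$, it suffices to show that this rational section is regular at every codimension one point $\xi\in\pi^{-1}(y)$.

At $\xi$, write $\sigma$ as a rational function $g$ times a generator of $\cF_m^0$. Consider a branch of $X_0$ at $\xi$. If its generic point does not map to $V_0$, then $g=0$ on it. Otherwise the branch maps to $\Spec R$, and $g^N$ is a unit times $\sigma^N/\ell^m$. In both cases $g$ vanishes at the closed point of the branch. As $\xi$ is a regular point or a node, $g$ lies in the maximal ideal of $\cO_{X_0,\xi}$. Since $(D_J)_0$ is reduced, $\sigma$ is a section of $\cF^0_{m,J}$ at $\xi$.

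The case $m=0$, $J=\emptyset$ shows that $\fr$ is the image of the maximal ideal of $\cO_{Y_0,y}$. The residue field extensions are separable, so $R$ is unramified.
\end{proof}

\subsection{Flatness of the stable model}

\begin{prop}\label{prop:flat}
Let $S=\Spec A$. Then every $j_*\cG_{m,J}$ is flat over $A$, with closed fiber $j_*\cG^0_{m,J}$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:flat}, we have to show that $j_*\cG_{m,J}\to j_*\cG^0_{m,J}$ is surjective. By induction, we may assume that the proposition holds over $A'$.

First consider a point $y$ of dimension $d-2$, with the notation above. The obstruction to lifting a section from $A'$ to $A$ is $A$-linear and takes values in a $k$-vector space. So by the induction hypothesis it factors through a map
\[\delta\colon M_{m,J}\to(R^1j_*\cG^0_{m,J})_y.\]
These maps satisfy the Leibniz rule. By \eqref{eq:onto} and Lemma \ref{lem:crepant}, they vanish on the image of $(\pi_*\cF^0_{m,J})_y$. In particular $\delta|_R$ is a derivation over $\cO_{Y_0,y}$, and it vanishes because $R$ is unramified. Thus all the maps $\delta$ are $R$-linear.

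Let $\sigma\in M_{m,J}$, let $\bar\sigma$ be its image in $M_{m,\emptyset}$, and put $u=\sigma^N/\ell^m\in R$. We have
\[N\bar\sigma^{N-1}\delta(\bar\sigma)=\delta(u\ell^m)=0,\]
so $u\,\delta(\bar\sigma)=0$. Since $u$ vanishes along $D_{V,J}$, multiplication by $u$ on $\cG^0_{m,J}$ factors through $\cG^0_{m,\emptyset}$. Hence $u^2\delta(\sigma)=0$. The ring $R/\fr$ is a product of fields, so there is $v\in R$ with $(1-u^2v)u\in\fr$. Lemma \ref{lem:radical} applies to $(1-u^2v)\sigma$, and therefore
\[\delta(\sigma)=\delta\bigl((1-u^2v)\sigma\bigr)+vu^2\delta(\sigma)=0.\]

It follows that the cokernels of the maps $j_*\cG_{m,J}\to j_*\cG^0_{m,J}$ are supported in dimension at most $d-3$. They are coherent, and they are finite in number up to twisting by $L$. Let $W\subseteq Z$ be the preimage of the complement of their supports. By Lemma \ref{lem:flat}, $W$ is flat over $A$ and satisfies (L2). Its closed fiber is an open subset of the stable model of $(X_0,\Delta_0)$, with complement of codimension at least $3$. Corollaries \ref{cor:fiber} and \ref{cor:codim3} now give the surjectivity everywhere.
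\end{proof}

\begin{proof}[Proof of Theorem \ref{main:model}]
Part (1) is Proposition \ref{prop:ample}. Since $Y$ is flat and projective, $\dim Y_s$ is locally constant. Where it is less than $d$, the scheme $Z$ is empty and there is nothing to prove. So assume that $\dim Y_s=d$.

Extend $\cG_{m,J}$ to a coherent sheaf on $Y$. By Proposition \ref{prop:flat}, it has a hull over every Artin subscheme of $S$. By Theorem \ref{thm:hull} it has a hull over $S$, which must be $j_*\cG_{m,J}$. So these sheaves are coherent and flat, and they commute with base change. In particular $Z$ is finite over $Y$ and flat over $S$, and its fibers are the stable models. It contains $V$, with complement of fiberwise codimension at least $2$, so the $D_{Z,i}$ are relative Mumford divisors. We have just proved (L2). Condition (L1) and ampleness follow from Corollary \ref{cor:fiber}, and (L3) is Theorem \ref{thm:Kflat} below. This proves (2).

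Since $Y$ and $Z$ are flat and proper, if $\nu_s$ is an isomorphism then $\nu$ is an isomorphism over a neighborhood of $s$. To prove closedness, we may assume that $S$ is a smooth connected curve and that $\nu$ is an isomorphism over its generic point. Then every $Y_s$ has pure dimension $d$. It is also reduced, being the ample model of a reduced scheme. So $\cO_{Y_s}\to\nu_*\cO_{Z_s}$ is injective. The two sheaves have the same Hilbert polynomial, so they are equal. This proves (3).
\end{proof}

\section{K-flatness}\label{sec:Kflat}

We keep the notation of Section \ref{sec:model}. The remaining part of Theorem \ref{main:model} is the following.

\begin{thm}\label{thm:Kflat}
The divisors $D_{Z,i}$ are K-flat.
\end{thm}

We may assume that $S=\Spec A$. We may also assume that $e=d-1\ge1$, since relative Mumford divisors on curves are Cartier. Put $P=\bP^e_A$.

For a projective $q\colon T\to\Spec A$ of dimension at most $e$, not necessarily flat, let $\omega_T=\mathcal H^{-e}(q^!A)$. The complex $q^!A$ has no cohomology in lower degrees. So every morphism $g\colon T_1\to T_2$ of such schemes, finite or not, has a trace $\Tr_g\colon g_*\omega_{T_1}\to\omega_{T_2}$, and these traces are transitive. If $g$ is finite, the trace identifies
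\begin{equation}\label{eq:finite}
g_*\omega_{T_1}=\mathcal Hom(g_*\cO_{T_1},\omega_{T_2}).
\end{equation}
A \emph{rational section} of $\omega_T$ is a section over the $e$-dimensional points. Applying \eqref{eq:finite} to a finite morphism $T\to P$, we see that $\omega_T$ embeds in its rational sections, and that a rational section is regular if it is regular at all points of dimension $e-1$.

Let $D$ be a relative Mumford divisor on a marked family $X$ over $A$. Near its generic points, $X$ is smooth, $D=(g=0)$, and $\omega_D=\Omega^d_{X/A}(D)|_D$. The rule $\alpha\mapsto\frac{dg}g\wedge\alpha$ defines an $\cO_D$-linear map $c_D$ from $\Omega^e_{D/A}$ to the rational sections of $\omega_D$.

For any morphism $\psi\colon D\to P$, the algebra $\psi_*\cO_D$ is finite and free at the generic point of $P$. Let $\tr_\psi$ be its trace there. The trace formula for residues (\cite[III.9, (R6)]{Har66}, \cite[Appendix A]{Con00}) states that, at the generic point of $P$,
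\begin{equation}\label{eq:residue}
\Tr_\psi\bigl(c_D(h\,\psi^*\beta)\bigr)=\tr_\psi(h)\,\beta\qquad\text{for }h\in\psi_*\cO_D,\ \beta\in\Omega^e_{P/A}.
\end{equation}
Here a universal sign has been absorbed into $c_D$.

\begin{lemma}\label{lem:criterion}
$D$ is K-flat if and only if $c_D(\Omega^e_{D/A})\subseteq\omega_D$.
\end{lemma}

\begin{proof}
Suppose that the inclusion holds, and let $\phi\colon X\to\bP^d_A$ be finite. Choose coordinates $y_0,\dots,y_d$ with $(0:\dots:0:1)\notin\phi(D)$. Projection from this point gives a finite morphism $\psi\colon D\to P$. On the chart $y_i\ne0$ of $P$, put $h=\phi^*(y_d/y_i)$. By \eqref{eq:residue}, all $\tr_\psi(h^l)$ are regular. By Newton's identities, the characteristic polynomial of $h$ has regular coefficients. It defines a relative Cartier divisor that agrees with $\phi_*D$ over the generic point of $P$. Neither has embedded points, so they are equal.

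Conversely, let $D$ be K-flat and embed $X\subseteq\bP^r_A$. Let $x_0,\dots,x_e$ be general linear forms over $k$. Their common zero set $\Lambda$ on $X_0$ is finite and disjoint from $D$, so they define a finite morphism $\psi\colon D\to P$. Put $u_i=x_i/x_0$. As the linear forms vary, the forms $du_1\wedge\dots\wedge du_e$ generate $\Omega^e_{D/A}$ at any given point. By \eqref{eq:finite} and \eqref{eq:residue}, it is therefore enough to show that $\tr_\psi(h)\in A[u]$ for every regular function $h$ on $D\cap(x_0\ne0)$.

By linearity we may assume that $h=G/x_0^l$, where $G$ is a form of degree $l\ge1$ over $k$ with no zero on $\Lambda$. Then $\phi=(x_0^l:\dots:x_e^l:G)$ is a finite morphism $X\to\bP_A^d$. The relative Cartier divisor $\phi_*D$ misses $(0:\dots:0:1)$, so its equation is monic in the last variable. This equation must be the characteristic polynomial of $h$ over $A\otimes k(u_1^l,\dots,u_e^l)$. Writing $t=\tr_\psi(h)$, we conclude that
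\begin{equation}\label{eq:average}
\sum_{\zeta\in\mu_l^e}t(\zeta_1u_1,\dots,\zeta_eu_e)\in A[u].
\end{equation}
An affine change of the coordinates $u$ affects neither $\Lambda$ nor $h$, so \eqref{eq:average} holds in all affine coordinates. Suppose that $t$ is not regular at some closed point. The affine group is doubly transitive, so we can choose coordinates in which this point is $(1,\dots,1)$ and $t$ is regular at all other points of $\mu_l^e$. This contradicts \eqref{eq:average}.
\end{proof}

We next describe the divisor $\pi_*D$ by traces. Let $D$ be one of the $D_i$, and let $y\in V$ be an $e$-dimensional point at which $V$ is smooth over $A$. Choose $u_1,\dots,u_e\in\cO_{V,y}$ that restrict to a transcendence basis of $k(y)$, and put $K=A\otimes k(u)$.

\begin{lemma}\label{lem:trace}
At $y$, the divisor $\pi_*D$ is the unique effective relative Cartier divisor $G$ such that every $h\in\cO_{V,y}$ has the same trace over $K$ on $\cO_{G,y}$ as on $(\pi_*\cO_D)_y$.
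\end{lemma}

\begin{proof}
The completion of $\cO_{V,y}$ is $K_1[[x]]$, with $K_1$ finite \'etale over $K$. The module $M=(\pi_*\cO_D)_y$ is flat over $A$, hence free over $K_1$. Its Fitting ideal is generated by the characteristic polynomial of $x$ on $M$. Likewise, any $G$ is defined by the characteristic polynomial of $x$ on $\cO_{G,y}$. The two polynomials agree if and only if all powers of $x$ have the same traces over $K_1$. This is equivalent to the stated condition, because the trace form of $K_1$ over $K$ is nondegenerate.
\end{proof}

The morphism $\nu$ need not be a closed immersion. The next lemma shows that it behaves like one for $e$-forms.

\begin{lemma}\label{lem:forms}
The map $\Omega^e_{Y/A}\to\nu_*\Omega^e_{Z/A}$ is surjective at every point $y\in\nu(Z)$ of dimension $d-2$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:flat} and Nakayama's lemma, we may assume that $A=k$. Use the notation of Lemma \ref{lem:radical}, and let $I\subseteq\Omega^e_R$ be the image. Since $R$ is unramified, $RI=\Omega^e_R$. Since $\fr$ comes from $\cO_{Y,y}$, we get $\fr\,\Omega_R^e=\fr I\subseteq I$.

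The residue fields of $R$ have transcendence degree $e-1$, so $\Omega^e_{R/\fr}=0$. Hence $\Omega_R^e$ is spanned modulo $\fr\,\Omega^e_R$ by the forms $h\,dg\wedge\beta$, with $h\in R$, $g\in\fr$ and $\beta\in\Omega^{e-1}_{Y,y}$. Such a form equals $d(hg)\wedge\beta-g\,dh\wedge\beta$, and both terms lie in $I$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Kflat}]
Write $D=D_i$ and $G=D_{Z,i}$. Let $T\subseteq Y$ be a thickening of $\pi(D)$ through which both $D\to Y$ and $G\to Y$ factor. Consider the two $\cO_T$-linear maps
\[t_1=\Tr_\pi\circ\,c_D\circ\pi^*,\qquad t_2=\Tr_\nu\circ\,c_G\circ\nu^*\]
from $\Omega^e_{T/A}$ to the rational sections of $\omega_T$. Since $D$ is K-flat, $t_1$ takes values in $\omega_T$ by Lemma \ref{lem:criterion}.

The sheaf $\Omega^e_{T/A}$ is generated by the forms $\psi^*\beta$, where $\psi\colon T\to P$ is a finite linear projection. By \eqref{eq:finite} and \eqref{eq:residue}, the sections $t_1(\psi^*\beta)$ and $t_2(\psi^*\beta)$ correspond to the functionals $h\mapsto\tr_{\psi\pi}(h)\beta$ and $h\mapsto\tr_{\psi\nu}(h)\beta$. These agree by Lemma \ref{lem:trace}. So $t_2=t_1$ also takes values in $\omega_T$.

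Now let $y\in\nu(G)$ have dimension $e-1$, and let $\alpha\in(\nu_*\Omega^e_{G/A})_y$. For every $h\in(\nu_*\cO_G)_y$, the form $h\alpha$ comes from $\Omega^e_{T/A}$ by Lemma \ref{lem:forms}. Hence $\Tr_\nu(h\,c_G(\alpha))$ is regular at $y$. By \eqref{eq:finite}, $c_G(\alpha)\in(\nu_*\omega_G)_y$. Thus $c_G$ takes regular values at all points of dimension $e-1$, and hence everywhere. Lemma \ref{lem:criterion} shows that $G$ is K-flat.
\end{proof}

\section{Wall-crossing morphisms}\label{sec:wall}

We begin with the conditions that the definition of $\cK_\cP$ imposes on the boundary of $\cP$.

\begin{lemma}\label{lem:clopen}
Let $(X,\Delta)\to S$ be locally stable with $K_{X/S}+\Delta$ nef over $S$. Then the set of $s$ for which $K_{X_s}+\Delta_s$ is semiample is open and closed.
\end{lemma}

\begin{proof}
It is open by Proposition \ref{prop:ample}. For closedness, we may assume that $S$ is a smooth curve whose generic point lies in this set. After a finite base change, the normalization of $X$ is a disjoint union of locally stable families with normal generic fibers. Its log canonical divisor is nef over $S$ and semiample on the generic fiber. So it is semiample over $S$ by \cite[Lemma 4.4]{MZ23}. Hence $K_{X_s}+\Delta_s$ is semiample on the normalization of each $X_s$, and we conclude by \cite{FG14}.
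\end{proof}

\begin{rem}\label{rem:boundary}
Suppose that $(X,\vb D)\to S$ is stable for all $\vb\in\cP^\circ$, and let $\vc\in\cP$. Then $(X,\vc D)$ satisfies (L1) and (L3), and $K_{X/S}+\vc D$ is nef. It also satisfies (L2) for $J=\emptyset$. Indeed, twisting $\omega^{[m]}(m\vc D)$ by a line bundle $\omega^{[N]}(N\vb D)$ with $N\gg0$ gives one of the sheaves attached to a point of $\cP^\circ$. If $\dim\cP=n$, the same argument applies to every $J$.

The substantial extra requirement is thus semiampleness. By Lemma \ref{lem:clopen}, applied over $S_{\rm red}$, it can be checked on one fiber over each connected component of $S$. By \cite[Theorem 1.4]{MZ23} and \cite{FG14}, it holds whenever $\vc\le\vb$ for some $\vb\in\cP^\circ$ with the same support. It always holds if one grants abundance for log canonical pairs, a proof of which has been announced in \cite{Ope26}. We do not use that result.
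\end{rem}

\subsection{Proof of main theorems}

\begin{proof}[Proof of Theorem \ref{main:wall}]
(1) Fix $\vb\in\cP^\circ$. By definition, $\cK_\cP$ is a full substack of $\cK_\vb$. It is covered by the open substacks $\cK_\cP^N$ on which $\omega^{[N]}(N\vc D)$ is invertible for every vertex $\vc$, where $N$ is sufficiently divisible. Modulo these line bundles, condition (L2) at all points of $\cP$ involves only finitely many sheaves. By Theorem \ref{thm:hull}, the flatness conditions on these sheaves and on the $\omega^{[N]}(N\vc D)$ are represented by a locally closed decomposition. On it, the remaining conditions are invertibility, the slc property and semiampleness at the vertices. These are open, the last one by Proposition \ref{prop:ample}. Together with ampleness at $\vb$, they imply the conditions at all other points by convexity. So $\cK_\cP^N\to\cK_\vb$ is a representable monomorphism of finite type, which proves (1).

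(2) Let $(X,D)\to S$ be an object of $\cK_\cP$. For $\vb\in\cP$, denote the ample model by $\pi_\vb\colon X\to Y_\vb$, and the stable model of Theorem \ref{main:model} by $Z_\vb$. Let $\vb\in\cQ^\circ$ and $\vc\in\cQ$. The log canonical divisors are nef throughout $\cQ$, so every curve contracted by $\pi_\vb$ is contracted by $\pi_\vc$. This gives a morphism $g\colon Y_\vb\to Y_\vc$, which is an isomorphism if $\vc\in\cQ^\circ$. In particular, the marked family $(Z,D_Z)=(Z_\vb,D_{Z_\vb})$ does not depend on $\vb\in\cQ^\circ$, and it is stable for all these coefficients.

We check the conditions at an arbitrary $\vc\in\cQ$, near a point $s\in S$. Let $H$ be the pullback to $X$ of a general very ample divisor on $Y_\vb$. After shrinking $S$, the family $(X,\vc D+H)\to S$ is locally stable, and its ample model is $Y_\vb$. By Theorem \ref{main:model}, $(Z,\vc D_Z+H_Z)\to S$ is stable. Here $H_Z$ is the pullback of the chosen divisor on $Y_\vb$, so it is Cartier. Hence $(Z,\vc D_Z)\to S$ is locally stable. By Corollary \ref{cor:fiber}, its log canonical divisor is fiberwise the pullback of an ample $\Q$-divisor on $Y_\vc$, so it is fiberwise semiample. Thus $(Z,D_Z)$ is an object of $\cK_\cQ$. Since the construction is canonical and commutes with base change, it defines $\alpha_{\cP\cQ}$.

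For the composition law, take $\vc\in\cR^\circ$. By the previous paragraph, the ample model $Y'$ of $(Z_\vb,\vc D_Z)$ is the Stein factorization of $Z_\vb\to Y_\vc$. Let $y$ be an essential point of a fiber of $Y_\vc$. Either $g$ is an isomorphism over $y$, or $g^{-1}(y)$ is a connected curve. In both cases, all points of $g^{-1}(y)$ are essential. So there is a large open set $V\subseteq Y_\vc$ over which $Z_\vb\to Y_\vb$ is an isomorphism. The finite morphism $Y'\to Y_\vc$ is then an isomorphism over $V$, and the preimage of $V$ is large in $Y'$. Hence the stable models of $(X,\vc D)$ and $(Z_\vb,\vc D_Z)$ are both $\Spec_{Y_\vc}j_*\cO_V$. Their divisors can be compared over Artin subschemes and at generic points, where they agree by Lemma \ref{lem:trace}.

(3) This follows from Theorem \ref{main:model}(3). The morphism of universal families is $\pi_\vb$.
\end{proof}

The next proof uses the compactification argument of \cite[proof of Theorem 6.2]{MZ23}.

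\begin{proof}[Proof of Theorem \ref{main:chambers}]
Assume (a), so that the family defines a morphism $S\to\cK_\cP$. For $\cQ\subseteq\cP$, let $\Phi_\cQ$ be its composition with $\alpha_{\cP\cQ}$, and let $\cM_\cQ\subseteq\cK_\cQ$ be the scheme-theoretic image. By the composition law, $\alpha_{\cQ\cR}$ restricts to a dominant morphism $\cM_\cQ\to\cM_\cR$ for $\cR\subseteq\cQ$. If $\cM_\cQ$ is proper, then this morphism is surjective and $\cM_\cR$ is proper. Moreover, for $\vb\in\cQ^\circ$ the morphism $\cM_\cQ\to\cK_\vb$ is then a proper monomorphism, hence a closed immersion with image $\cM_\vb$.

It therefore suffices to find a decomposition such that $\cM_{\cP_i}$ is proper for each maximal cell $\cP_i$. This property is preserved under refinement, and it can be checked separately for each irreducible component of $S_{\rm red}$. It is unchanged if we replace such a component by a variety dominating it. So we may assume that $S$ is a smooth variety and that the components of the generic fiber are geometrically irreducible. We treat the connected components of $X$ separately.

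Let $(X^\nu,\Gamma+\vb D^\nu)$ be the normalization, and take a log resolution. By weak semistable reduction \cite{AK00}, after shrinking $S$ and making a finite base change, the resolution with its reduced boundary extends to a locally stable family $W$ over a smooth projective $\overline S\supseteq S$. After a small modification we may assume that all boundary components are $\Q$-Cartier \cite[Corollary 3.5]{MZ23}. Let $\Theta_\vb$ be the divisor on $W$ that extends the strict transform of $\Gamma+\vb D^\nu$ plus the reduced exceptional divisor.

For every real $\vb\in\cP$, the family $(W,\Theta_\vb)\to\overline S$ is locally stable, and its generic fiber has a good minimal model. Hence $(W,\Theta_\vb)$ has a good minimal model over $\overline S$ \cite[Theorem 4.1]{MZ23}. By \cite[Theorem 5.1]{MZ23}, there is a finite rational decomposition $\cP=\bigcup\cP_i$ such that the ample model of $(W,\Theta_\vb)$ over $\overline S$ is constant on each $\cP_i^\circ$.

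Let $\cP_i$ be a maximal cell and let $\vb\in\cP_i^\circ\subseteq\cP^\circ$. The ample model is then a stable family that extends $(X^\nu,\Gamma+\vb D^\nu)$. By \cite[Corollary 4.15]{MZ23}, it is the normalization of a stable family $(\overline X,\vb\overline D)\to\overline S$ extending $(X,\vb D)$. Neither the normalization nor the gluing involution depends on $\vb\in\cP_i^\circ$, so neither does $(\overline X,\overline D)$ \cite[Proposition 5.3]{Kol13}. As $\overline S$ is reduced, this family is locally stable with nef log canonical divisor at every point of $\cP_i$. By Lemma \ref{lem:clopen}, it defines a morphism $\overline S\to\cK_{\cP_i}$ extending $\Phi_{\cP_i}$. Its image is the support of $\cM_{\cP_i}$. Hence $\cM_{\cP_i}$ is proper, which completes case (a).

Now assume (b). By \cite[Theorem 6.2(2)]{MZ23}, there is a finite rational decomposition of $\cP$ such that the marked family $Z_\cQ\to S$ underlying the semi-log-canonical model is constant on the interior of each cell $\cQ$. For $\vb\in\cQ$, the normalized generic fiber of $Z_\cQ$ is a weak log canonical model of the normalized generic fiber of $(X,\vb D)$. The latter has a log canonical model by assumption. So the log canonical divisor of the former is semiample, and big on each component. By \cite{FG14} and Lemma \ref{lem:clopen}, $Z_\cQ$ defines a morphism $\Phi_\cQ\colon S\to\cK_\cQ$.

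If $\cR$ is a face of $\cQ$, then $\alpha_{\cQ\cR}\circ\Phi_\cQ$ and $\Phi_\cR$ have the same generic fiber. Indeed, both are obtained from the log canonical models of the normalized components by the gluing induced from $X$. Since $S$ is normal and $\cK_\cR$ has finite diagonal, the two morphisms are isomorphic. It remains to apply case (a) to each $\Phi_\cQ$ and to take a common refinement of the resulting decompositions.
\end{proof}

\section{Examples}\label{sec:examples}

The following examples explain the two choices made in the formulation of Theorem \ref{main:wall}.

\subsection{Moduli stacks vary inside a chamber}

\begin{exa}\label{ex:jump}
Let $A=k[\epsilon]/(\epsilon^2)$, and let $X=(uv=z^2)\subseteq\bP^3_A$ be the quadric cone, in coordinates $u,v,z,w$. For $c_1,c_2\in k$, consider the families of lines
\[D_1=(u=z-c_1\epsilon w=0),\qquad D_2=(v=z-c_2\epsilon w=0).\]
Let $D_3$ be cut out by a general sextic over $k$. The three divisors are flat, hence K-flat. The closed fiber is a klt stable pair for every $\vb\in(0,1)^2\times(\frac13,1)$.

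Only (L2) at the vertex remains to be examined. Set $w=1$, and cover the complement of the vertex by $(u\ne0)$ and $(v\ne0)$. The transition function of $m_1D_1+m_2D_2$ is
\[\frac{(z-c_1\epsilon)^{m_1}}{(z-c_2\epsilon)^{m_2}}=z^{m_1-m_2}\Bigl(1-(m_1c_1-m_2c_2)\frac\epsilon z\Bigr).\]
If $m_1c_1=m_2c_2$, then $\cO_X(m_1D_1+m_2D_2)$ is a constant family near the vertex, so it is flat and commutes with base change. Conversely, suppose that it has these properties and that $m_1-m_2$ is even. Then it is invertible, since its closed fiber is. But $1/z$ is a nonzero class in the second local cohomology of the cone: on the double cover $u=x^2$, $v=y^2$, $z=xy$, it becomes $1/(xy)$. Hence $m_1c_1=m_2c_2$.

Thus $(X,\vb D)\to\Spec A$ is stable if and only if $b_1c_1=b_2c_2$. The first order deformations allowed by $\cK_\vb$ therefore change whenever $b_1/b_2$ changes. So no chamber decomposition can identify the stacks $\cK_\vb$ together with their universal families.
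\end{exa}

\subsection{The ample model need not be demi-normal}

\begin{exa}\label{ex:planes}
Let $C\subseteq\bP^2$ be an octic whose only singularity is an ordinary quadruple point $p$. Let $X_1$ be the blowup of $p$, with exceptional curve $E$, strict transform $C_1$ and line class $\lambda$. Then
\[K_{X_1}+E+bC_1\sim_\Q(8b-3)\lambda-(4b-2)E.\]
Glue two copies of $(X_1,C_1)$ by the identity of $E$, and call the result $(X,D)$. The pair $(X,bD)$ is stable for $\frac12<b\le1$, and $(X,D)$ is a point of $\cK_{[1/2,1]}$.

At $b=\frac12$ the double curve is contracted. The ample model consists of two planes meeting at one point, so it is not $S_2$. The wall-crossing morphism sends $(X,D)$ to the disjoint union of two copies of $(\bP^2,\frac12C)$. By Theorem \ref{main:wall}(3), the connected component of $(X,D)$ in $\cK_{[1/2,1]}$ contains no normal pair.
\end{exa}

\end{document}
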